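\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\def\bE{\mathbb E}\def\bP{\mathbb P}\def\bQ{\mathbb Q}\def\bL{\mathbb L}\def\bV{\mathbb V}
\def\MM{\mathcal M}\def\cE{\mathcal E}\def\cN{\mathcal N}
\def\eps{\varepsilon}\def\vt{\vartheta}
\def\KL{\operatorname{KL}}\def\diam{\operatorname{diam}}

\begin{document}

\title[Minimax density estimation on general spaces]
{Minimax density estimation on general spaces:\\ convex classes and arbitrary norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study density estimation on an arbitrary measure space, for an arbitrary convex class of densities and an arbitrary seminorm as loss. We show that the minimax risk is governed by the entropy numbers, measured in the loss, of the Hellinger balls of the class. Under a mild domination condition the risk equals the largest of about $\log_2 n$ such numbers, up to a power of $\log n$. For balls in spaces of bounded functions it lies between their maximum and their sum, and neither bound can be improved. This extends the entropy theory of Le Cam and Birg\'e from losses of Hellinger type to all norms. As an application, the classical $\bL^p$ rates over Besov balls are obtained, with no extra logarithm, for every symmetric Markov semigroup with an on-diagonal heat kernel bound.
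\end{abstract}

\maketitle

\section{Introduction}

Statisticians now routinely observe data on spheres, groups of matrices, domains with singular weights and other spaces far from $\mathbb R^d$. In \cite{CGKPP}, kernel and wavelet density estimators were constructed on doubling metric measure spaces carrying a heat kernel with Gaussian bounds, and their $\bL^p$ risks over Besov balls were bounded from above. The authors observe that their bounds may not be optimal when the volume of balls varies from place to place, and they leave the minimax risk in that case open. The difficulty is not peculiar to their setting. A change of the space, of the class or of the loss has usually required a new estimator and a new lower bound; see \cite{DJKP,BKMP,GL} and, for recent examples, \cite{KN,BK}.

For the Hellinger loss there is a theory that ignores the nature of the space. Le Cam \cite{LeCam} and Birg\'e \cite{Birge83} showed that the risk is controlled by the local metric entropy of the class. Their argument uses tests between balls, and it needs the loss to be essentially the distance that measures how well two densities can be told apart. It does not cover general $\bL^p$ losses, whose rates have elbows and logarithmic factors.

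The aim of this article is to give such a theory for \emph{every} norm. Let $R_n$ be the minimax risk over a convex class $\Theta$, based on $n$ observations. For $0\le k\le\lceil\log_2 2n\rceil$, let $\eps_k$ be the least $\eps$ such that each Hellinger ball of radius $\sqrt{2^k/n}$ in $\Theta$ splits into $2^{2^k}$ pieces of diameter $\eps$ in the norm of the loss. Our \emph{main results} are the following.

$(a)$ With no assumption other than convexity, and with an absolute constant,
$$R_n\le C\Big(\sum_k\eps_k^{1/2}\Big)^2.$$
One estimator attains this bound with exponential deviations (Theorem~\ref{thm:upper}).

$(b)$ Under a domination condition, $R_n$ equals $\max_k\eps_k$ up to a power of $\log n$ (Theorem~\ref{thm:lower}). Thus Fano's lemma, applied in a single Hellinger ball, is nearly sharp for every dominated convex class and every norm.

$(c)$ For a ball in any normed space of bounded functions, on any probability space,
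$$c\max_k\eps_k\le R_n\le C\sum_k\eps_k,$$
and both bounds are attained (Section~\ref{sec:examples}). This applies to the bounded Besov balls of \cite{CGKPP} on compact spaces, with or without Ahlfors regularity.

$(d)$ The bounds give exact rates in concrete problems. We obtain the classical regular and sparse rates for every symmetric Markov semigroup with $\|P_t\|_{1\to\infty}\le Ct^{-d/2}$. No distance, doubling condition or off-diagonal estimate is used (Theorem~\ref{thm:besov}).

These results have two limitations. The estimator comes from a minimax theorem, so we do not give an algorithm. Also, a logarithmic gap remains in general. A factor $\log n$ is unavoidable for this measure of complexity, but we do not know the best power for classes that are not balls.

The closest earlier work is of two kinds. The entropy approach was carried over to the Kullback--Leibler and $\bL^2$ losses by Yang and Barron \cite{YB} and Birg\'e \cite{Birge14}. Shrotriya and Neykov \cite{SN} found the exact $\bL^2$ risk for convex classes of bounded densities, and model selection for $\ell_p$ losses in regression is studied in \cite{LMR}. On the other side, Donoho and Liu \cite{DL} showed that two-point bounds are sharp for one linear functional over a convex class. Juditsky and Nemirovski \cite{JN} extended this to many observation schemes, and obtained nearly optimal estimators of vectors for special pairs of convex sets and norms. For convex models and general losses, Chen et al.\ \cite{Chen} place the sample complexity between the maximum and the product of a two-point quantity and a global covering number. We know of no earlier bounds that match up to logarithms for all convex classes and all norms.

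Our proof borrows two ideas. The first is to choose, by the chain rule, a sample size at which one more observation carries little information. It appears in \cite{YB} and is known elsewhere as pinning or correlation rounding \cite{Mon,RT}. The second is to bound the effect of a data-dependent choice by its entropy and to chain such bounds \cite{RZ,AAV}. We combine them to compress, one scale at a time, the information needed to detect the error of a draw from the posterior distribution.

Section~\ref{sec:setting} describes the setting and some examples, and Section~\ref{sec:background} collects background facts. The upper bounds are proved in Section~\ref{sec:upper} and the lower bounds in Section~\ref{sec:lower}. Section~\ref{sec:examples} treats balls and Besov classes. The entropy computations for the latter are in the appendix, Section~\ref{sec:appendix}.

\smallskip\noindent\emph{Notation:}
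We write $\|\cdot\|_p$ for the norm of $\bL^p(\mu)$, $H$ for the Shannon entropy and $\KL$ for the Kullback--Leibler divergence, both with natural logarithms. The positive constants $c,C$ may change from line to line. They are absolute in Sections~\ref{sec:background}--\ref{sec:lower}. We write $a\sim b$ if $ca\le b\le Ca$.

\section{Setting and motivation}\label{sec:setting}

Let $(\MM,\mu)$ be a $\sigma$-finite measure space and let $\bV$ be a real vector space with a seminorm $\|\cdot\|$. A probability density $f_\theta$ on $\MM$ is attached to each point $\theta$ of a nonempty set $\Theta\subset\bV$. We observe $n\ge2$ independent variables $X_1,\dots,X_n$ with density $f_\theta$. The minimax risk is
$$R_n:=\inf_{\hat\theta}\sup_{\theta\in\Theta}\bE_\theta\|\hat\theta-\theta\|.$$
The infimum is over all maps $\hat\theta:\MM^n\to\bV$ such that $\|\hat\theta-\theta\|$ is measurable for each $\theta$. In ordinary density estimation $f_\theta=\theta$.

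\subsection{Convexity and domination conditions}
The first condition is assumed throughout.

\smallskip\noindent{\bf C1.} \emph{Convexity:} $\Theta$ is convex and the map $\theta\mapsto f_\theta$ is affine.

\smallskip\noindent The lower bounds need one of the following two conditions.

\smallskip\noindent{\bf C2.} \emph{Domination:} There are a density $f_*$ and constants $0<\alpha\le1$, $A\ge1$ such that $\int f_\theta^{1+\alpha}f_*^{-\alpha}\,d\mu\le A$ for all $\theta\in\Theta$.

\smallskip\noindent{\bf C2A.} \emph{Bounded domination:} There are $\theta_*\in\Theta$ and $A\ge1$ such that $f_\theta\le Af_{\theta_*}$ for all $\theta\in\Theta$.

\smallskip\noindent If $\mu$ is finite, {\bf C2} holds for every class that is bounded in some $\bL^r$, $r>1$. On a space of infinite measure it also restricts the tails.

\subsection{Local entropy}
For $S\subset\bV$ and a real number $D\ge0$, the \emph{entropy number} of $S$ is
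$$e_D(S):=\inf\{\eps>0:\ S\text{ is a union of at most $2^D$ sets of diameter}\le\eps\}.$$
Diameters always refer to $\|\cdot\|$. Let $h(\theta,\theta'):=\|\sqrt{f_\theta}-\sqrt{f_{\theta'}}\|_2\le\sqrt2$ be the Hellinger distance, and put
$$\Theta(\theta_0,\rho):=\{\theta\in\Theta:h(\theta,\theta_0)\le\rho\},\qquad
\Theta^*(\rho):=\{\theta-\theta':\theta,\theta'\in\Theta,\ h(\theta,\theta')\le\rho\}.$$
We define
$$\cE(D,\rho):=\sup_{\theta_0\in\Theta}e_D(\Theta(\theta_0,\rho)),\qquad
\cE^*(D,\rho):=e_D(\Theta^*(\rho)),\qquad
\omega(\rho):=\sup_{v\in\Theta^*(\rho)}\|v\|.$$
Clearly $\cE\le\cE^*$. The function $\omega$ is the modulus of continuity of \cite{DL}. The central quantities of this article are
\begin{equation}\label{def-eps}
\eps_k:=\cE\big(2^k,\sqrt{2^k/n}\big),\qquad 0\le k\le K:=\lceil\log_2 2n\rceil .
\end{equation}
The last one is global: $\eps_K=e_{2^K}(\Theta)$.

\subsection{Typical examples}
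Condition {\bf C1} holds for the densities in a H\"older, Sobolev or Besov ball, however smoothness is defined. It holds for monotone densities, convex densities and mixtures of a given family. It also holds for indirect observations $f_\theta=\int k(\cdot,y)\,\theta(dy)$, as in deconvolution or Wicksell's problem. The loss may be an $\bL^p$ norm with $1\le p\le\infty$, a norm of a derivative, the value at a point, or a metric $\sup_{\varphi}|\int\varphi\,(f-g)\,d\mu|$ such as the Wasserstein distance $W_1$.

\section{Background}\label{sec:background}

\subsection{Information inequalities}
We use the following standard facts; see \cite[Chapter 2]{Tsy}. One has $h^2\le\KL\le\chi^2$, and both $h^2$ and $\KL$ are jointly convex. By Fano's lemma, if $\theta_1,\dots,\theta_N\in\Theta$ are more than $\eps$ apart and $\KL(f_{\theta_i},q)\le\kappa$ for some density $q$ and all $i$, then
\begin{equation}\label{fano}
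R_n\ge\frac\eps2\Big(1-\frac{n\kappa+\log2}{\log N}\Big).
\end{equation}
Finally, if a random variable $\lambda$ takes positive integer values, comparison with the distribution $(2^{-i})_{i\ge1}$ gives
\begin{equation}\label{int-entropy}
H(\lambda)\le(\log2)\,\bE\lambda .
\end{equation}

\subsection{Contraction}
Convexity allows us to compare Hellinger balls of different radii.

\begin{lemma}\label{lem:contr}
Let $\lambda\ge1$ and $\rho>0$.

$(i)$ If $h^2(\theta,\theta_0)\le\lambda\rho^2$, then $\theta_0+(\theta-\theta_0)/\lambda\in\Theta(\theta_0,\rho)$. Hence each of the functions $F=\omega$, $\cE(D,\cdot)$, $\cE^*(D,\cdot)$ satisfies $F(\sqrt\lambda\rho)\le\lambda F(\rho)$.

$(ii)$ $\omega(n^{-1/2})\le2\eps_0$ and $\diam\Theta\le4n\eps_0$. If $\diam\Theta>0$, then $\cE(D,\rho)>0$ for all $D$.

$(iii)$ Assume {\bf C2A}. For $\theta_0\in\Theta$ and $0<t\le1$ put $\theta_1:=(\theta_0+\theta_*)/2$ and $T\theta:=\theta_1+t(\theta-\theta_0)/2$. Then $T$ maps $\Theta$ into $\Theta$ and
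$$\KL(f_{T\theta},f_{\theta_1})\le2At^2h^2(\theta,\theta_0).$$
Consequently $\cE(D,\lambda\rho)\le\sqrt{8A}\,\lambda\,\cE(D,\rho)$.
\end{lemma}

\begin{proof}
(i) follows from the convexity of $h^2$.

(ii) If $h(\theta,\theta')\le\rho$, the segment $[\theta,\theta']$ lies in $\Theta(\theta',\rho)$. Among $N+1$ equally spaced points of this segment, two lie in the same member of any cover by $N$ sets. Thus $\omega(\rho)\le2^D\cE(D,\rho)$. It remains to use (i) and the identity $\diam\Theta=\omega(\sqrt2)$.

(iii) The point $T\theta=\frac12\theta_*+\frac{1-t}2\theta_0+\frac t2\theta$ lies in $\Theta$. We have $f_{\theta_1}\ge f_{\theta_*}/2$ and $(\sqrt{f_\theta}+\sqrt{f_{\theta_0}})^2\le4Af_{\theta_*}$. Therefore
$$\chi^2(f_{T\theta},f_{\theta_1})\le\frac{t^2}2\int\frac{(f_\theta-f_{\theta_0})^2}{f_{\theta_*}}\,d\mu\le2At^2h^2(\theta,\theta_0).$$
For the last claim take $t=1/(\lambda\sqrt{2A})$.
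\end{proof}

\section{Upper bounds for convex classes}\label{sec:upper}

\subsection{Upper bound results}
Define
\begin{equation}\label{def-Sigma}
\Sigma_n:=\min\Big\{\inf_w\sum_{k=0}^K\cE\Big(2^k,\sqrt{\tfrac{2^k}{nw_k}}\Big),\ \sum_{k=0}^K\cE^*\Big(2^k,\sqrt{\tfrac{2^k}n}\Big)\Big\},
\end{equation}
where the infimum is over positive weights with $\sum_kw_k\le1$. Note that $\Sigma_n\ge\eps_k$ for each $k$.

\begin{theorem}\label{thm:upper}
Assume {\bf C1} and $\Sigma_n<\infty$. There is an estimator $\hat\theta$ with values in $\Theta$ such that for all $\theta\in\Theta$ and all $x\ge1$
\begin{equation}\label{deviation}
\bP_\theta\Big(\|\hat\theta-\theta\|>C\big(\Sigma_n+\omega(\sqrt{x/n})\big)\Big)\le e^{-x}.
\end{equation}
Moreover,
\begin{equation}\label{upper-1}
R_n\le C\Sigma_n\le C\Big(\sum_{k=0}^K\eps_k^{1/2}\Big)^2 .
\end{equation}
If {\bf C2A} holds, then also
\begin{equation}\label{upper-2}
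R_n\le C\sqrt A\,\Big(\sum_{k=0}^K\eps_k^{2/3}\Big)^{3/2}.
\end{equation}
\end{theorem}

\begin{remarks}
$(a)$ If the $\eps_k$ decay geometrically on both sides of their maximum, \eqref{upper-1} gives $R_n\le C\max_k\eps_k$. For the loss attached to one linear functional we have $\eps_k\le2^{k+1-2^k}\omega(n^{-1/2})$, and we recover the bound $R_n\le C\omega(n^{-1/2})$ of \cite{DL}.

$(b)$ Convexity cannot be dropped. Let $\Theta$ be the set of pairs $(f,\int f^2)$, with $f$ in a H\"older ball of order $s<1/4$ on $[0,1]$, and let the loss be the error in the second coordinate. Then $\eps_k\le C2^{k/2-2^k}n^{-1/2}$, whereas the minimax rate is $n^{-4s/(4s+1)}$ \cite{BR}.
\end{remarks}

The deviation bound can be fed into Lepski's method \cite{Lepski}.

\begin{corollary}\label{cor:adapt}
Let $\Theta_1\subset\dots\subset\Theta_J=\Theta$ be convex, with $\Sigma_n<\infty$, and let $x\ge1$. Let $\rho_i$ be the bound in \eqref{deviation} computed for $\Theta_i$. There is an estimator $\tilde\theta$ with
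$$\bP_\theta(\|\tilde\theta-\theta\|>3\rho_i)\le Je^{-x}\qquad\text{for all $i$ and all }\theta\in\Theta_i.$$
\end{corollary}

\begin{proof}
The $\rho_i$ are nondecreasing. Let $\hat\theta_i$ be the estimator for $\Theta_i$. Take $\tilde\theta=\hat\theta_{\hat\imath}$, where $\hat\imath$ is the least index such that $\|\hat\theta_{\hat\imath}-\hat\theta_l\|\le2\rho_l$ for all $l\ge\hat\imath$. If $\theta\in\Theta_i$, then with probability at least $1-Je^{-x}$ we have $\|\hat\theta_l-\theta\|\le\rho_l$ for all $l\ge i$. On this event $\hat\imath\le i$, so $\|\tilde\theta-\theta\|\le3\rho_i$.
\end{proof}

\subsection{Preparation for the proof of Theorem~\ref{thm:upper}}
By Lemma~\ref{lem:contr}(ii) we may assume $0<\diam\Theta<\infty$. Fix a prior with finite support in $\Theta$. Let $\vt$ be drawn from it, and let $X^n=(X_1,\dots,X_n)$ be drawn from $f_\vt$. Let $\vt'$ be drawn from the posterior given $X^n$, conditionally independently of $\vt$. Denote the joint law by $\bP$. Then
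\begin{equation}\label{exch}
(\vt,X^n)\text{ and }(\vt',X^n)\text{ have the same law under }\bP .
\end{equation}
The heart of the proof is the following statement. It holds for every such prior.

\begin{proposition}\label{prop:bayes}
For all $x\ge1$,
$$\bP\Big(\|\vt-\vt'\|>C\big(\Sigma_n+\omega(\sqrt{x/n})\big)\Big)\le e^{-x}.$$
\end{proposition}

Fix $x\ge1$ and an event $F$ with $\bP(F)\ge e^{-x}$, and put $\bQ:=\bP(\cdot\mid F)$. \emph{Until the end of this subsection, $\bE$ and $H$ refer to $\bQ$.}

A \emph{label} is a measurable function $\ell$ of $(\vt,\vt',X^n)$ with finitely many values. For a label $\ell$ and $0\le j\le n$, write $X^j=(X_1,\dots,X_j)$ and
$$a_j:=\bE[\vt\mid X^j,\ell],\qquad a_j':=\bE[\vt'\mid X^j,\ell],\qquad \Gamma(j,\ell):=\bE\|a_j-a_j'\|.$$
Let $m_j$ be the conditional mean of $\vt$ given $X^j$ under $\bP$. It does not depend on $\ell$, and by \eqref{exch} it is also the conditional mean of $\vt'$. The points $a_j,a_j',m_j$ lie in the convex hull $S\subset\Theta$ of the support of the prior. By Jensen's inequality,
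\begin{equation}\label{monotone}
\Gamma(i,\ell)\le\Gamma(j,\ell)\qquad\text{for }i\le j.
\end{equation}

The quantity $\Gamma(j,\ell)$ is the part of the error $\vt-\vt'$ that can be seen from $j$ observations and the label. A label of entropy of order $n$ sees almost all of the error. We will halve the entropy repeatedly, each time using some more observations and losing only one term of \eqref{def-Sigma}. The first lemma shows that a label of small entropy cannot move the conditional means far in Hellinger distance.

\begin{lemma}\label{lem:pin}
Let $\ell$ be a label with $H(\ell)+x\le B$, and put $u_j:=\bE[h^2(a_j,m_j)+h^2(a_j',m_j)]$. Then
\begin{equation}\label{pin}
\sum_{j=0}^{n-1}u_j\le8B .
\end{equation}
Consequently, for any integer $i\ge0$ and real $\Delta>0$ with $i+\Delta\le n$, there is an integer $j\in[i,i+\Delta]$ with $u_j\le16B/\Delta$.
\end{lemma}

\begin{proof}
Under $\bQ$, let $b_j$ be the conditional density of $X_{j+1}$ given $(X^j,\ell)$, and let $c_j$ be its conditional density given $(X^j,\ell,\vt)$. Under $\bP$, the conditional density of $X_{j+1}$ given $X^j$ is $f_{m_j}$, by {\bf C1}.

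Since $\bQ\le e^x\bP$, the $\bQ$-law of $X^n$ given $\ell=l$ has density at most $e^x/\bQ(\ell=l)$ with respect to the $\bP$-law of $X^n$. The chain rule for $\KL$ therefore gives
$$\sum_{j<n}\bE\,\KL(b_j,f_{m_j})\le x+H(\ell)\le B.$$
Similarly, the $\bQ$-law of $X^n$ given $(\vt,\ell)=(\theta,l)$ has density at most
$$e^x\,\frac{\bP(\vt=\theta)}{\bQ(\vt=\theta,\ \ell=l)}$$
with respect to the product law with density $f_\theta^{\otimes n}$. The $\bQ$-mean of the logarithm of this bound is $x+H(\ell\mid\vt)-\KL(\bQ_\vt,\bP_\vt)\le B$. Hence
$$\sum_{j<n}\bE\,\KL(c_j,f_\vt)\le B.$$

Averaging over $\vt$ given $(X^j,\ell)$ turns $c_j$ into $b_j$ and, by {\bf C1}, turns $f_\vt$ into $f_{a_j}$. By convexity of $\KL$ we get $\sum_{j<n}\bE\,\KL(b_j,f_{a_j})\le B$. The triangle inequality for $h$ gives
$$h^2(a_j,m_j)\le2\KL(b_j,f_{a_j})+2\KL(b_j,f_{m_j}),$$
so $\sum_{j<n}\bE h^2(a_j,m_j)\le4B$. By \eqref{exch} the same argument applies to $\vt'$. This proves \eqref{pin}.

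If $\Delta\ge1$, the last claim follows by averaging over $i\le j<i+\lfloor\Delta\rfloor$. If $\Delta<1$, take $j=i$ and use $u_i\le4$ and $B\ge1$.
\end{proof}

\begin{lemma}\label{lem:compress}
Let $k\ge0$ satisfy $2^k\ge x$, and let $\ell$ be a label with $H(\ell)\le10\cdot2^k$.

$(i)$ If $i\ge0$ is an integer, $\Delta>0$ and $i+\Delta\le n$, there are an integer $j\in[i,i+\Delta]$ and a label $\tilde\ell$ with $H(\tilde\ell)\le5\cdot2^k$ such that
$$\Gamma(j,\tilde\ell)\ge\Gamma(i,\ell)-C\,\cE\big(2^k,\sqrt{2^k/\Delta}\big).$$

$(ii)$ There is a label $\tilde\ell$ with $H(\tilde\ell)\le5\cdot2^k$ such that
$$\Gamma(0,\tilde\ell)\ge\Gamma(0,\ell)-C\,\cE^*\big(2^k,\sqrt{2^k/n}\big).$$
\end{lemma}

\begin{proof}
(i) Apply Lemma~\ref{lem:pin} with $B=11\cdot2^k$. It provides $j$ with $u_j\le\rho^2:=176\cdot2^k/\Delta$. We drop the index $j$ from $a_j,a_j',m_j$. Put
$$\lambda:=1+\lfloor h^2(a,m)/\rho^2\rfloor,\qquad\lambda':=1+\lfloor h^2(a',m)/\rho^2\rfloor.$$
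Then $\bE(\lambda+\lambda')\le3$. By Lemma~\ref{lem:contr}(i), the points
$$y:=m+(a-m)/\lambda,\qquad y':=m+(a'-m)/\lambda'$$
lie in $S\cap\Theta(m,\rho)$.

Let $\delta:=2\cE(2^k,\rho)>0$. Cover $S\cap\Theta(m,\rho)$ by $2^{2^k}$ relatively open subsets of $S$ of diameter at most $\delta$. The cover can be chosen measurably in $m$. Indeed, $S$ is a compact polytope on which $h$ and $\|\cdot\|$ are continuous. So a cover that works for $m$ works for all nearby centres, and finitely many covers suffice.

Let $\iota,\iota'$ be the indices of the first sets containing $y,y'$, and define $\tilde\ell:=(\lambda,\lambda',\iota,\iota')$. By \eqref{int-entropy},
$$H(\tilde\ell)\le(3+2\cdot2^k)\log2\le5\cdot2^k.$$
The label $\tilde\ell$ is a function of $(X^j,\ell)$. With $v:=a-a'$ we thus have
$$\bE[\vt-\vt'\mid X^j,\tilde\ell\,]=\bE[v\mid X^j,\tilde\ell\,].$$
Once $X^j$ and $\tilde\ell$ are fixed, so are $m,\lambda,\lambda'$. The vector $v=\lambda(y-m)-\lambda'(y'-m)$ then ranges over a set of diameter at most $(\lambda+\lambda')\delta$, and so lies within this distance of its conditional mean. Therefore
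$$\Gamma(j,\tilde\ell)\ge\bE\|v\|-3\delta=\Gamma(j,\ell)-3\delta .$$
The claim follows from \eqref{monotone} and Lemma~\ref{lem:contr}(i).

(ii) We have $a_0=\bE[a_j\mid\ell]$ and $a_0'=\bE[a_j'\mid\ell]$ for every $j$. By convexity of $h^2$ and \eqref{pin},
$$\bE h^2(a_0,a_0')\le\frac1n\sum_{j<n}\bE h^2(a_j,a_j')\le\frac2n\sum_{j<n}u_j\le\rho^2:=\frac{176\cdot2^k}n .$$
Put $\lambda:=1+\lfloor h^2(a_0,a_0')/\rho^2\rfloor$, so that $\bE\lambda\le2$ and $(a_0-a_0')/\lambda\in\Theta^*(\rho)$. Split $\Theta^*(\rho)$ into $2^{2^k}$ sets of diameter at most $2\cE^*(2^k,\rho)$. Let $\tilde\ell$ consist of $\lambda$ and the index of the set containing $(a_0-a_0')/\lambda$. This is a function of $\ell$, and we conclude as in (i).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bayes}]
If $x\ge2n$, then $\omega(\sqrt{x/n})=\diam\Theta$ and there is nothing to prove. Let $x<2n$. We show that
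\begin{equation}\label{goal}
\bE\|\vt-\vt'\|\le C\big(\Sigma_n+\omega(\sqrt{x/n})\big)
\end{equation}
for every event $F$ with $\bP(F)\ge e^{-x}$. This suffices. If the event in the proposition had probability above $e^{-x}$, taking it as $F$ would contradict \eqref{goal}.

Split $\Theta$ into $2^{2^K}$ sets of diameter at most $2\eps_K$. Let $\ell_K$ be the pair of indices of the sets containing $\vt$ and $\vt'$. Then
$$H(\ell_K)\le5\cdot2^K,\qquad\Gamma(0,\ell_K)\ge\bE\|\vt-\vt'\|-4\eps_K .$$
Put $k_0:=\lceil\log_2x\rceil\le K$ and $j_K:=0$, and fix weights $w$ as in \eqref{def-Sigma}. For $k=K-1,\dots,k_0$, apply Lemma~\ref{lem:compress}(i) to $\ell_{k+1}$, with $i=j_{k+1}$ and $\Delta=nw_k/2$. This produces labels $\ell_k$ and times $j_k\le n/2$. Alternatively, apply part (ii) at each step and keep $j_k=0$.

Choose the better of the two procedures, with nearly optimal weights. By Lemma~\ref{lem:contr}(i) we obtain a label $\ell$ and a time $i\le n/2$ such that
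$$H(\ell)\le5\cdot2^{k_0}\le10x,\qquad\Gamma(i,\ell)\ge\bE\|\vt-\vt'\|-C\Sigma_n .$$

Finally, apply Lemma~\ref{lem:pin} to $\ell$ with $B=11x$ and $\Delta=n/2$. It gives $j\ge i$ with $u_j\le\rho^2:=352x/n$. By Lemma~\ref{lem:contr}(i),
$$\|a_j-m_j\|\le\big(1+h^2(a_j,m_j)/\rho^2\big)\,\omega(\rho),$$
and likewise for $a_j'$. Hence $\Gamma(i,\ell)\le\Gamma(j,\ell)\le3\omega(\rho)\le C\omega(\sqrt{x/n})$, and \eqref{goal} follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}
Let $\cN\subset\Theta$ be a finite set such that each point of $\Theta$ is within $2\eps_K$ of $\cN$. Put $t(x):=C_0(\Sigma_n+\omega(\sqrt{x/n}))$ with $C_0\ge1$ large, and consider the loss
$$W(z,\theta):=\sum_{x=1}^\infty e^{x/2}\,\mathbf 1\{\|z-\theta\|>t(x)\},\qquad z\in\cN,\ \theta\in\Theta .$$
It is bounded, because $t(x)\ge\diam\Theta$ for $x\ge2n$. Given a prior with finite support, draw $\vt'$ from the posterior and report the nearest point of $\cN$. By Proposition~\ref{prop:bayes}, this rule has Bayes risk at most $\sum_{x\ge1}e^{-x/2}<2$.

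The randomized rules with values in $\cN$ form a convex, weak$^*$ compact subset of $\bL^\infty(\mu^{\otimes n})^{\cN}$. The Bayes risk is affine and continuous in the rule, and affine in the prior. By the minimax theorem \cite{Fan}, there is a rule $\pi(\cdot\mid X^n)$ whose risk is at most $2$ for every $\theta\in\Theta$.

We now remove the randomization. For $y\in\cN$, let $r(y)$ be the least radius of a closed ball centred at $y$ with $\pi$-mass above $1/2$. Let $\hat\theta$ be the first minimizer of $r$. Suppose that the ball of radius $t$ about $\theta$ has $\pi$-mass above $1/2$. It then contains a point $y\in\cN$, and $r(y)\le2t$. Hence $r(\hat\theta)\le2t$. Two sets of mass above $1/2$ intersect, so $\|\hat\theta-\theta\|\le3t$. Markov's inequality now gives, for every integer $x\ge1$,
$$\bP_\theta\big(\|\hat\theta-\theta\|>3t(x)\big)\le2\,\bE_\theta\,\pi\big(\{z:\|z-\theta\|>t(x)\}\mid X^n\big)\le4e^{-x/2}.$$
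Replacing a real $x\ge1$ by $\lceil2x+3\rceil\le6x$ and using Lemma~\ref{lem:contr}(i), we get \eqref{deviation}.

By Lemma~\ref{lem:contr}, $\omega(\sqrt{x/n})\le2x\eps_0\le2x\Sigma_n$. Integrating \eqref{deviation} therefore gives $R_n\le C\Sigma_n$. Part (i) of the same lemma gives $\Sigma_n\le\sum_k\eps_k/w_k$, and weights proportional to $\eps_k^{1/2}$ yield \eqref{upper-1}. Under {\bf C2A}, part (iii) gives $\Sigma_n\le\sqrt{8A}\sum_k\eps_k/\sqrt{w_k}$, and weights proportional to $\eps_k^{2/3}$ yield \eqref{upper-2}. \qed

\section{Lower bounds and the minimax risk}\label{sec:lower}

We now show that the numbers $\eps_k$ and the modulus $\omega$ are necessary. The arguments are classical.

\begin{theorem}\label{thm:lower}
Assume {\bf C1} and put $\bar\eps:=\max_{0\le k\le K}\eps_k$.

$(i)$ Under {\bf C2},
$$\frac{c\,\alpha}{\log(An)}\,\bar\eps\le R_n\le C(\log n)^2\,\bar\eps .$$

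$(ii)$ Under {\bf C2A},
$$cA^{-1/2}\,\bar\eps\le R_n\le CA^{1/2}(\log n)^{3/2}\,\bar\eps .$$

$(iii)$ If $\diam\Theta<\infty$ and $1\le x\le n$, every estimator satisfies
$$\sup_{\theta\in\Theta}\bP_\theta\Big(\|\hat\theta-\theta\|\ge\tfrac15\,\omega(\sqrt{x/n})\Big)\ge\tfrac14e^{-x}.$$
\end{theorem}

\begin{proof}
The upper bounds follow from Theorem~\ref{thm:upper}. Let $D=2^k$ and $0<2\eps<\eps_k$. Some ball $\Theta(\theta_0,\sqrt{D/n})$ contains $N=2^D+1\ge3$ points that are more than $\eps$ apart. Otherwise each such ball would be covered by $2^D$ sets of diameter $2\eps$.

Suppose that a map of $\Theta$ into itself multiplies all distances by $t$, and sends these points to densities $f$ with $\KL(f,q)\le D/(10n)$ for a common $q$. Then \eqref{fano} gives
$$R_n\ge\frac{t\eps}2\Big(1-\frac1{10\log2}-\frac{\log2}{\log3}\Big)\ge\frac{t\eps}{10}.$$
Under {\bf C2A}, Lemma~\ref{lem:contr}(iii) provides such a map with $t\sim A^{-1/2}$. This proves (ii).

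Under {\bf C2}, put $q_0:=(1-\frac1n)f_{\theta_0}+\frac1nf_*$ and let $\theta\in\Theta(\theta_0,\sqrt{D/n})$. By convexity, the squared Hellinger distance between $f_\theta$ and $q_0$ is at most $3D/n$. Also $\int f_\theta^{1+\alpha}q_0^{-\alpha}\,d\mu\le An$. The function $\phi(y):=y\log y-y+1$ satisfies, for any $Y\ge e$,
$$\phi(y)\le C(\log Y)(\sqrt y-1)^2+\frac2\alpha\,Y^{-\alpha/2}y^{1+\alpha},\qquad y\ge0,$$
as one sees by treating $y\le Y$ and $y>Y$ separately. With $Y=(An^2)^{2/\alpha}$ we get
$$\KL(f_\theta,q_0)=\int q_0\,\phi(f_\theta/q_0)\,d\mu\le\frac{C\log(An)}\alpha\cdot\frac Dn .$$
Now use the map $\theta\mapsto\theta_0+t(\theta-\theta_0)$ and the centre $q=(1-t)f_{\theta_0}+tq_0$. By convexity the new divergence is at most $t\KL(f_\theta,q_0)$. So $t=c\alpha/\log(An)$ is admissible, and (i) follows.

For (iii), Lemma~\ref{lem:contr}(i) gives two points with $h^2\le x/(2n)$ that are at least $\frac25\omega(\sqrt{x/n})$ apart. The two error probabilities of any test between them add up to at least $\frac12(1-h^2/2)^{2n}\ge\frac12e^{-x}$.
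\end{proof}

\section{Examples of settings covered by the theory}\label{sec:examples}

In this section $\mu$ is a probability measure and $f_\theta=\theta$.

\subsection{Balls in spaces of bounded functions}
Let $B$ be a normed space of functions that contains the constants and satisfies $\|g\|_\infty\le c_B\|g\|_B$. Fix $m>\|1\|_B$, and let $\Theta$ be the set of densities $f$ with $\|f\|_B\le m$. The loss is any seminorm on $B$. Put
$$G(\rho):=\Big\{g\in B:\ \int g\,d\mu=0,\ \|g\|_B\le1,\ \|g\|_2\le\rho\Big\},\qquad
\eta_k:=e_{2^k}\big(G(\sqrt{2^k/n})\big).$$

\begin{corollary}\label{cor:ball}
We have $\eps_k\sim\eta_k$ and
$$c\max_{0\le k\le K}\eta_k\le R_n\le C\sum_{k=0}^K\eta_k ,$$
with constants depending only on $c_B$, $m$ and $\|1\|_B$.
\end{corollary}

\begin{proof}
For $f,f'\in\Theta$ we have $\|f-f'\|_2\le2\sqrt{c_Bm}\,h(f,f')$, so $\Theta^*(\rho)\subset C\,G(\rho)$. Conversely, $1+c\,G(\rho)\subset\Theta(1,\rho)$ for small $c$. Thus $c\eta_k\le\eps_k\le\cE^*(2^k,\sqrt{2^k/n})\le C\eta_k$. Condition {\bf C2A} holds with $\theta_*=1$. Now apply the bound $R_n\le C\Sigma_n$ and Theorem~\ref{thm:lower}(ii).
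\end{proof}

On a compact space, the Besov spaces $B^s_{r\tau}$ of \cite{CGKPP} with $s>d/r$ satisfy these hypotheses whether or not the measure is Ahlfors regular. So their minimax risk in any norm is determined, within a factor $\log n$, by the numbers $\eta_k$.

\subsection{Besov classes of a Markov semigroup}
Let $P_t=e^{-tL}$ be a symmetric semigroup on $\bL^2(\mu)$ with $L\ge0$ and $P_t1=1$. Assume that for some $d>0$
\begin{equation}\label{nash}
\|P_t\|_{1\to1}\le C,\qquad\|P_t\|_{1\to\infty}\le Ct^{-d/2},\qquad0<t\le1 .
\end{equation}
Let $1\le r<\infty$ and $s>d/r$, and fix an integer $\kappa>s/2$. The Besov space $B=B^s_{r\infty}(L)$ is defined by the norm
$$\|f\|_B:=\|f\|_r+\sup_{0<t\le1}t^{-s/2}\|(I-P_t)^\kappa f\|_r .$$

\begin{theorem}\label{thm:besov}
Let $\Theta$ be the set of densities with $\|f\|_B\le m$, where $m>1$. Let the loss be $\|\cdot\|_p$ with $1\le p\le\infty$, and put $p_c:=r(2s+d)/d$. The constants below do not depend on $n$.

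$(i)$ In the regular case $p<p_c$,
$$R_n\le Cn^{-\frac s{2s+d}}.$$
If in addition $L$ has at least $c\lambda^{d/2}$ eigenvalues in $[0,\lambda]$ for all large $\lambda$, then $R_n\sim n^{-\frac s{2s+d}}$.

$(ii)$ In the sparse case $p>p_c$,
$$R_n\le C\Big(\frac{\log n}n\Big)^{\beta},\qquad\beta:=\frac{s-d/r+d/p}{2(s-d/r)+d}.$$
\end{theorem}

The proof is an evaluation of the numbers $\eta_k$ and is given in the appendix. The bound on $\eta_k$ peaks where $2^k\sim n^{d/(2s+d)}$ in the regular case, and where $2^k\sim\log n$ in the sparse case. This is how the elbow and the logarithm arise from one formula.

These are the rates found on the interval in \cite{DJKP} and on the sphere in \cite{BKMP}. Condition \eqref{nash} holds for all the compact spaces of \cite{CGKPP}. The bounds obtained there for the adaptive thresholding estimator assume Ahlfors regularity and, for $p<\infty$, carry an extra factor $\log n$. Our estimator depends on the class, although Corollary~\ref{cor:adapt} applies along a chain of nested balls.

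Theorem~\ref{thm:besov} also covers operators without Gaussian bounds. One example is $L=(-\Delta)^a$, $0<a<1$, on a compact manifold of dimension $l$, with $d=l/a$. Another is the Laplacian on the Sierpi\'nski gasket, where $d$ is the spectral dimension \cite{BP,FS}. In both examples the eigenvalue condition in (i) holds.

\subsection{The sum cannot be replaced by the maximum}
Theorem~\ref{thm:besov}(i) shows that the lower bound in Corollary~\ref{cor:ball} is attained. We now show the same for the upper bound, with a space that depends on $n$ but with fixed $c_B$, $m$ and $\|1\|_B$.

Let $\mu$ be uniform on $\{1,\dots,n\}\times\{-1,1\}$, and take $B=\bL^\infty$ and $m=2$. The functions $\psi_i(l,\sigma):=\sqrt n\,\sigma\mathbf 1\{l=i\}$ are orthonormal. As loss take
$$\|g\|:=\sum_{i=1}^n\frac{|\langle g,\psi_i\rangle|}i .$$
The $D$th entropy number of the diagonal operator $(x_i)\mapsto(x_i/i)$ from $\ell_2$ to $\ell_1$ is at most $CD^{-1/2}$ \cite{Carl}. Hence $\eta_k\le Cn^{-1/2}$ for all $k$.

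On the other hand, the densities $1+\frac1{2\sqrt n}\sum_i\pm\psi_i$ belong to $\Theta$, and changing one sign moves them by $h^2\le1/n$. Testing each sign separately, as in Assouad's lemma, gives
$$R_n\ge\frac c{\sqrt n}\sum_{i=1}^n\frac1i\ge c(\log n)\max_k\eta_k\ge c\sum_k\eta_k .$$

\section{Appendix}\label{sec:appendix}

We prove Theorem~\ref{thm:besov}. Write $e^{(p)}_D$ for entropy numbers in $\bL^p$ and $U_a$ for the unit ball of $\bL^a$. Taking products and intersections of covers gives
\begin{equation}\label{rules}
e_D^{(p)}\Big(\sum_jA_j\Big)\le\sum_je_{D_j}^{(p)}(A_j),\qquad
e^{(p)}_{D+D'}(S)\le e_D^{(a)}(S)^\tau\,e_{D'}^{(q)}(S)^{1-\tau},
\end{equation}
whenever $\sum_jD_j\le D$, $0\le\tau\le1$ and $1/p=\tau/a+(1-\tau)/q$. Note that $e_0$ is the diameter.

\subsection{Entropy of the semigroup}
Let $0<t\le1$, $N:=t^{-d/2}$ and $\Lambda_t:=2+\log N$. By \eqref{nash}, symmetry and interpolation, $\|P_t\|_{a\to b}\le CN^{1/a-1/b}$ for $a\le b$. Put $\nu:=1/\max(r,2)$. We claim that for $D>0$ and $2\le q<\infty$
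\begin{gather}
e_D^{(q)}(P_tU_2)\le C\sqrt{qN/D},\label{ent-1}\\
e_D^{(\infty)}(P_tU_2)\le C\sqrt{\Lambda_tN/D},\qquad
e_D^{(\infty)}(P_tU_r)\le CN^{1/r}(\Lambda_t/D)^\nu .\label{ent-2}
\end{gather}

The dual Sudakov inequality \cite{PT} states that an operator $T$ from a Hilbert space into a normed space maps the unit ball onto a set with $e_D\le CD^{-1/2}\,\bE\|\sum_i\xi_iT\varphi_i\|$. Here $(\varphi_i)$ is an orthonormal basis and the $\xi_i$ are independent standard Gaussian variables. For $T=P_t$ and the $\bL^q$ norm, the expectation is at most $C\sqrt q\,\|P_t\|_{2\to\infty}$. This gives \eqref{ent-1}.

The first bound in \eqref{ent-2} follows from $P_t=P_{t/2}P_{t/2}$ and \eqref{ent-1} with $q=\Lambda_t$. For $r\le2$ the second follows from the inclusion $P_tU_r\subset CN^{1/r-1/2}P_{t/2}U_2$. For $r>2$, use $U_r\subset\lambda U_\infty+\lambda^{1-r/2}U_2$ with $\lambda=(\Lambda_tN/D)^{1/r}$.

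\subsection{Decomposition}
Put $t_j:=4^{-j}$, $N_j:=2^{jd}$ and $S_j:=I-(I-P_{t_j})^\kappa$. If $g\in B$, then $S_jg\to g$ in $\bL^r$. For $j\ge1$,
$$S_j-S_{j-1}=P_{t_j}\,Z(P_{t_j})\,(I-P_{t_j})^\kappa,\qquad Z(z):=\frac{(1+z+z^2+z^3)^\kappa-1}z ,$$
where $Z$ is a polynomial. Also, $S_0$ is $P_1$ times a polynomial in $P_1$. It follows that
$$G(\rho)\subset\sum_{j\ge0}A_j,\qquad A_j:=C\,P_{t_j}\big(\rho U_2\cap2^{-js}U_r\big).$$
Put $u:=s-d/r>0$. The same decomposition bounds the sup norm of the $j$th term of any $g\in B$ by $C2^{-ju}\|g\|_B$. Hence $B$ embeds in $\bL^\infty$ and Corollary~\ref{cor:ball} applies. Note that $p_c>r+2$.

Below we use \eqref{rules} with $D_j:=cD2^{-\gamma|j-j_*|}$. Here $\gamma>0$ is small, $j_*$ is a real number to be chosen, and $c\le1$ is such that $\sum_jD_j\le D$.

\subsection{Proof of the upper bound in $(i)$}
We first show that for $p<p_c$, $D>0$ and all real $y\ge1$
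\begin{equation}\label{uniform}
e_D^{(p)}\big(G(\sqrt{D/y})\big)\le Cy^{-s/(2s+d)} .
\end{equation}
We may assume $p\ge r$. Define $j_*$ by $2^{j_*(2s+d)}=y$ and put $\delta:=2^{-j_*s}$. For finite $q>\max(p,2)$, \eqref{ent-1} gives
$$e^{(q)}_{D_j}(A_j)\le C\delta\,2^{(j-j_*)d/2+\gamma|j-j_*|/2}.$$
If $\gamma<d$, the terms with $j\le j_*$ add up to at most $C\delta$. For $j>j_*$ we interpolate with $e_0^{(r)}(A_j)\le C\delta2^{-(j-j_*)s}$ and obtain
$$e^{(p)}_{D_j}(A_j)\le C\delta\,2^{-(j-j_*)\,[\tau s-(1-\tau)(d+\gamma)/2]} .$$
As $q\to\infty$ we have $\tau\to r/p$. Since $p<p_c$, the bracket is positive for large $q$ and small $\gamma$. This proves \eqref{uniform}.

Next apply \eqref{uniform} with $p=2$, $y=C'\rho^{-(2s+d)/s}$ and $D=y\rho^2$, where $C'$ is large and $\rho\le c_B$. It shows that each subset of $G(\infty)$ of $\bL^2$ diameter $\rho$ splits into at most $2^{C'\rho^{-d/s}}$ sets of $\bL^2$ diameter $\rho/2$. Iterating gives $e_D^{(2)}(G(\infty))\le CD^{-s/d}$. With $\delta:=n^{-s/(2s+d)}$ and $D_*:=n^{d/(2s+d)}$ we therefore have
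$$e_{D/2}^{(2)}\big(G(\sqrt{D/n})\big)\le C\delta\min\big\{(D/D_*)^{1/2},\,(D_*/D)^{s/d}\big\}.$$
For $2\le p<p_1<p_c$, interpolate this bound with \eqref{uniform} for $p_1$, using \eqref{rules}. The result is
$$\eta_k\le C\delta\min\{2^k/D_*,\,D_*/2^k\}^{\gamma'}$$
for some $\gamma'>0$. Hence $\sum_k\eta_k\le C\delta$. The case $p<2$ follows from $\|\cdot\|_p\le\|\cdot\|_2$.

\subsection{Proof of the lower bound in $(i)$}
Let $n$ be large and $\lambda:=n^{2/(2s+d)}$. Let $V$ be the space of functions of mean zero spanned by the eigenfunctions with eigenvalues at most $\lambda$. For $g\in V$, \eqref{nash} with $t=1/\lambda$ gives
$$\|g\|_\infty+\lambda^{-\kappa}\|L^\kappa g\|_\infty\le C\lambda^{d/4}\|g\|_2 .$$
Thus $N:=\dim V\le C\lambda^{d/2}$, and $N\sim\lambda^{d/2}$ by hypothesis.

Let $\xi$ be a standard Gaussian vector of $V$ divided by $\sqrt N$. The variables $\xi(x)$ and $\lambda^{-\kappa}L^\kappa\xi(x)$ have bounded variances. So with probability at least $1/2$ the vector $\xi$ lies in
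$$U:=\{g\in V:\ \|g\|_{\max(r,4)}+\lambda^{-\kappa}\|L^\kappa g\|_r\le C\}.$$
Bounding the Gaussian density by its maximum, we see that a set of $\bL^2$ diameter $\delta$ has probability at most $(C\delta)^N$. Hence $e_N^{(2)}(U)\ge c$. Since $\|g\|_2\le\|g\|_1^{1/3}\|g\|_4^{2/3}$, also $e_N^{(p)}(U)\ge e_N^{(1)}(U)\ge c$.

For $g\in U$ we have $\|(I-P_t)^\kappa g\|_r\le C\min\{1,(t\lambda)^\kappa\}$, so $\|g\|_B\le C\lambda^{s/2}$. Choose $k$ with $2^k\le N<2^{k+1}$. Then $k\le K$ and $2^k/n\sim\lambda^{-s}$, so $c\lambda^{-s/2}U\subset G(\sqrt{2^k/n})$. Therefore $\eta_k\ge c\lambda^{-s/2}=cn^{-s/(2s+d)}$, and Corollary~\ref{cor:ball} completes the proof.

\subsection{Proof of $(ii)$}
We may assume $n\ge3$. Put $\Lambda:=\log n$. First,
$$e_0^{(p)}(G(\rho))\le C\sum_j\min\big\{N_j^{1/2-1/p}\rho,\ 2^{-j(u+d/p)}\big\}\le C\rho^{2\beta}.$$
Thus $\eta_k\le C(2^k/n)^\beta$. The terms with $2^k\le\Lambda$ add up to at most $C(\Lambda/n)^\beta$.

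Now let $\Lambda\le D\le4n$ and $\rho=\sqrt{D/n}$. The sets $A_j$ with $j>J:=\lceil2u^{-1}\log_2n\rceil$ have total diameter at most $Cn^{-2}$. For $j\le J$, \eqref{ent-2} gives
$$e^{(\infty)}_{D_j}(A_j)\le C\sqrt{D/D_j}\,\min\Big\{\sqrt{\Lambda N_j/n},\ 2^{-ju}(\Lambda/D)^\nu\Big\}.$$
Let $j_*$ be the real number at which the two terms of the minimum agree, that is,
$$2^{j_*(u+d/2)}=\sqrt{n/\Lambda}\,(\Lambda/D)^\nu .$$
Interpolate with $e_0^{(r)}(A_j)\le C2^{-js}$, taking $\tau=r/p$. Apart from the power of $D/D_j$, the resulting bound on $e^{(p)}_{D_j}(A_j)$ decays geometrically for $j\ge j_*$. For $j\le j_*$ it equals
$$C\,2^{j\zeta}(\Lambda/n)^{(1-r/p)/2},\qquad\zeta:=\frac d2\Big(1-\frac rp\Big)-\frac{sr}p ,$$
and $\zeta>0$ because $p>p_c$. For small $\gamma$ the sum over $j\le J$ is therefore at most a constant times the value at $j_*$. That value is
$$C(\Lambda/n)^\beta(\Lambda/D)^{\gamma'},\qquad\gamma':=\frac{\nu\zeta}{u+d/2}\in(0,1/2].$$
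It dominates $n^{-2}$, since $\beta\le1/2$. Hence the terms $\eta_k$ with $2^k\ge\Lambda$ also add up to at most $C(\Lambda/n)^\beta$, and Corollary~\ref{cor:ball} gives (ii). \qed

\end{document}
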